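# Full-Matrix Adaptive Regret Requires Quadratic Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Full-matrix methods for online convex optimization, such as AdaGrad and the Online Newton Step, learn the geometry of the gradients and can have far smaller regret than gradient descent. In dimension $d$ they store a $d\times d$ matrix, and much effort has gone into avoiding this cost. We show that it cannot be avoided. With $M$ bits of memory, a learner can remove the effect of only about $M/d$ eigenvalues of the gradient covariance, and must pay the gradient descent price for the rest. This matches Frequent Directions sketching up to logarithmic factors. We then show that, slightly below $d^2$ bits, every randomized learner has regret $T^{1/2-\epsilon}$ over $T$ rounds on an oblivious sequence of losses for which AdaGrad has regret $O((dT)^{1/4})$. The same lower bound holds for exp-concave losses, so logarithmic regret also requires nearly quadratic memory.

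## 1. Introduction

Online convex optimization is the standard framework for analyzing adaptive gradient methods. In each of $T$ rounds, a learner picks a point $w_t$ in the unit ball $\mathbb B\subset\mathbb R^d$ and is then shown a convex, 1-Lipschitz loss $f_t$. Its regret against a comparator $u\in\mathbb B$ is
$$R_T(u)=\sum_{t=1}^T\{f_t(w_t)-f_t(u)\}.$$
Let $g_t$ be a subgradient of $f_t$ at $w_t$, and write $G_t=\sum_{s\le t}g_sg_s^\top$ and $G=G_T$. Tuned gradient descent has regret $O(\sqrt{\operatorname{tr}G})$ and stores a single vector (Zinkevich, 2003). We ask how much memory is needed to do better.

The source of the cost is easy to see. Given positive definite matrices $H_0\preceq H_1\preceq\cdots$, the regularized leader plays
$$w_t=\arg\min_{w\in\mathbb B}\Big\{\eta\sum_{s<t}\langle g_s,w\rangle+\tfrac12w^\top H_{t-1}w\Big\}$$
and satisfies (McMahan, 2017)
$$R_T(u)\le\frac{u^\top H_Tu}{2\eta}+\frac\eta2\sum_{t=1}^Tg_t^\top H_{t-1}^{-1}g_t.\tag{1}$$
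Full-matrix AdaGrad weights each direction by the square root of its eigenvalue (Duchi et al., 2011; see also McMahan and Streeter, 2010). With $H_t=(I+G_t)^{1/2}$ it gives
$$R_T(u)\le\frac{u^\top(I+G)^{1/2}u}{2\eta}+\eta\operatorname{tr}G^{1/2}.\tag{2}$$
The advantage of (2) lies in its dependence on the comparator (Cutkosky, 2020): large gradients cost little when they are nearly orthogonal to $u$. Obtaining it in this way means storing $G_t$.

Two lines of research bear on whether this storage is necessary. The first designs cheaper learners, using Kronecker factors (Gupta et al., 2018), matrix-free updates (Cutkosky and Sarlós, 2019), or low-rank sketches (Luo et al., 2016; Luo et al., 2019; Feinberg et al., 2023). Each recovers full-matrix behavior only on favorable sequences. Frequent Directions is known to be space-optimal for approximating $G$ (Ghashami et al., 2016), but a learner is under no obligation to approximate $G$. To our knowledge, it has remained open how much memory a guarantee such as (2) requires.

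The second line studies memory in offline optimization, following a question of Woodworth and Srebro (2019). Marsden et al. (2022) proved that the optimal query complexity requires superlinear memory. Blanchard et al. (2023) and Chen and Peng (2023) raised this to nearly quadratic memory, with query bounds below $d^2$. The closest work to ours is Blanchard (2024), on finding a point in a convex set that contains a ball of radius $\varrho$. With $d^{1+\delta}$ bits, deterministic methods need roughly $\varrho^{-2(1-\delta)/(1+\delta)}$ queries and randomized methods roughly $\varrho^{-2(1-4\delta)}$. These bounds match gradient descent only near linear memory, and the second is vacuous beyond $d^{5/4}$ bits. Our regret bounds approach the gradient descent exponent almost up to $d^2$ bits, for randomized learners.

We proceed as follows. Section 2 describes the memory model and records what sketching achieves. Section 3 contains the two main results, a lower bound for every spectrum (Section 3.1) and a nearly optimal lower bound in the horizon (Section 3.2). Section 4 applies them to AdaGrad and to curved losses. All proofs are in the Appendix.

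## 2. Constructing Learners with Bounded Memory

We write $\lambda_1(G)\ge\lambda_2(G)\ge\cdots$ for eigenvalues, and $\|\cdot\|$ for the Euclidean and operator norms. We restrict only what the learner carries from one round to the next.

**Assumption 1.** *The learner has a state $s_t\in\{0,1\}^M$, where $M\ge d$ and $s_1$ is fixed. For a random seed $\omega$ and measurable maps $\phi_t,\psi_t$,*
$$w_t=\phi_t(s_t,\omega)\in\mathbb B,\qquad s_{t+1}=\psi_t(s_t,f_t,\omega).$$

This model is generous to the learner. It sees the whole loss function, computes without limit within a round, and is not charged for storing its seed. The seed is independent of the adversary's randomness. As usual, the comparator may be chosen in hindsight.

Our benchmark is Frequent Directions with the discarded mass added back to the diagonal. The result below is a variant of those of Luo et al. (2016), Luo et al. (2019) and Feinberg et al. (2023). We prove it in order to have a statement in bits.

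**Theorem 1.** *Let $1\le k\le d/2$ and $\eta>0$. There is a deterministic learner with $M=O(kd\log(dT))$ such that, for all losses and all $u\in\mathbb B$,*
$$R_T(u)\le\frac C\eta\Big\{1+u^\top Gu+\frac1k\sum_{j>k}\lambda_j(G)\Big\}+C\eta k\log(1+T),$$
*where $C$ is an absolute constant.*

We focus on comparators with $u^\top Gu\le1$, for which preconditioning is most valuable. Tuning $\eta$ then gives regret of order
$$\Big\{\Big(k+\sum_{j>k}\lambda_j(G)\Big)\log(1+T)\Big\}^{1/2}.\tag{3}$$
The $k$ leading eigenvalues have disappeared, while the others enter just as they do for gradient descent.

## 3. Lower Bounds and the Cost of Forgetting

### 3.1 Dependence on the Spectrum

Our first main result is that no use of memory can remove the tail sum in (3).

**Theorem 2.** *Suppose Assumption 1 holds and $k$ is an even integer with*
$$32(M/d+\log_2T+16)\le k\le d/256.$$
*Let $\mu_1\ge\dots\ge\mu_d\ge0$ be integers with $(\sum_j\mu_j)^2\le T$. Then there are an adversary, which chooses a linear loss after seeing $w_t$, and a comparator $u\in\mathbb B$ such that, with probability one,*
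$$\sum_j\{\lambda_j(G)-\mu_j\}_+\le1\qquad\text{and}\qquad u^\top Gu\le1,\tag{4}$$
*while*
$$\mathbb E R_T(u)\ge2^{-20}\Big(\sum_{j>k}\mu_j\Big)^{1/2}.$$

Theorems 1 and 2 determine the tradeoff between memory and regret on the class (4). They differ only by logarithmic factors in memory and regret, and by the term $k$ in (3), which the tail dominates whenever $\mu_{2k}\ge1$. For a flat spectrum the tail is a constant fraction of the trace. Thus, for an absolute constant $c>0$ and $T\le2^{cd}$, a learner with $cd^2$ bits improves on gradient descent by at most a constant factor on that class.

The adversary draws vectors from a hidden subspace and gives a noisy hint of their sum. From each vector it subtracts the best prediction based on the hint and the learner's play, so the learner gains nothing on average. A learner that has forgotten the subspace predicts partly outside it. These errors accumulate into a slow drift, which the comparator collects.

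### 3.2 Dependence on the Horizon

Theorem 2 spreads the drift over many rounds, so it certifies regret of at most $T^{1/4}$. Its adversary also reacts to the learner. Our second main result removes both restrictions.

**Theorem 3.** *Let $T=n^p$ for positive integers $n$ and $p$, and suppose that*
$$d\le M\le\frac{d^2}{40000\,p^3n}.$$
*There is a distribution over convex 1-Lipschitz losses $f_1,\dots,f_T$ and unit vectors $u$, not depending on the learner, such that $u^\top Gu\le1$ for any plays and subgradients, and every learner satisfying Assumption 1 has*
$$\mathbb E R_T(u)\ge\frac{\sqrt T}{12\,(3000\sqrt p)^p}.$$

Choosing $n$ to be a power of $\log T$ gives a simpler statement.

**Corollary 1.** *Fix $\epsilon\in(0,1/2)$. If $T$ is sufficiently large in terms of $\epsilon$ and*
$$d\le M\le d^2/(\log T)^{4+1/\epsilon},\tag{5}$$
*then the conclusion of Theorem 3 holds with $\mathbb E R_T(u)\ge T^{1/2-\epsilon}$.*

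Gradient descent attains $O(\sqrt T)$, so the exponent $1/2$ cannot be raised.

The losses test $w_t$ against $p$ hidden matrices, using random probes refreshed on $p$ nested time scales. This architecture is due to Blanchard (2024). The principle that a short string cannot describe many independent near-null vectors of a random matrix is central to Marsden et al. (2022). We combine the two through symmetrization with a ghost sample, which is related to the resampling in Chen and Peng (2023). Each level then multiplies the horizon by $n$ and divides the loss per round by only $O(\sqrt{pn})$, which is what preserves the exponent.

## 4. Applications

### 4.1 Full-Matrix AdaGrad

If $u^\top Gu\le1$ then $u^\top(I+G)^{1/2}u\le\sqrt2$, and always $\operatorname{tr}G^{1/2}\le\sqrt{dT}$. Taking $\eta=(dT)^{-1/4}$ in (2) therefore gives regret at most $2(dT)^{1/4}$. Using $H_t=I+G_t$ in (1) gives $O(\sqrt{d\log T})$. Table 1 compares these rates with Corollary 1. For any fixed $a,\delta>0$ and $T=\lceil d^{1+a}\rceil$, every learner with $d^{2-\delta}$ bits misses the AdaGrad guarantee by a polynomial factor.

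**Table 1.** Regret when $u^\top Gu\le1$. Memory is given up to logarithmic factors.

| Learner | Memory | Regret |
|---|---|---|
| Gradient descent | $d$ | $O(\sqrt T)$ |
| Any learner | $d^{2-\delta}$ | at least $T^{1/2-\epsilon}$, under (5) |
| Full-matrix AdaGrad | $d^2$ | $O((dT)^{1/4})$ |
| Regularized leader, $H_t=I+G_t$ | $d^2$ | $O(\sqrt{d\log T})$ |

### 4.2 Exp-Concave Losses and Regression

A loss $\ell$ is $\alpha$-exp-concave if $e^{-\alpha\ell}$ is concave. For Lipschitz losses of this kind, the Online Newton Step has regret $O(d\log T)$ (Hazan et al., 2007). Almost none of this improvement survives a memory restriction.

**Corollary 2.** *Fix $\epsilon\in(0,1/2)$, let $T$ be sufficiently large, and suppose Assumption 1 and (5) hold. Expected regret at least $T^{1/2-\epsilon}$ can be forced with each of the following:*

(a) *an oblivious sequence of 1-Lipschitz, $\frac12$-exp-concave losses;*

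(b) *squared losses $(1+\langle x_t,w\rangle)^2$, or logistic losses $\log(1+e^{\langle x_t,w\rangle})$, where $x_t\in\mathbb B$ is chosen after $w_t$.*

For a deterministic learner, part (b) yields a fixed data sequence.

## 5. Discussion

The matrix stored by full-matrix methods is an intrinsic cost of their guarantees. When the gradient spectrum decays quickly, a sketch captures most of the benefit, and Theorem 2 shows that no other summary of the past does substantially better. When it decays slowly, a learner with subquadratic memory is left with essentially the guarantee of gradient descent.

These are worst-case results with large constants, and they do not predict performance on a particular data set. Several questions remain. Can the logarithmic gaps between Theorems 1 and 2 be closed? Does Corollary 1 hold with regret of exact order $\sqrt T$? Can a randomized learner do better when the losses are both linear and oblivious? Does Corollary 2(b) extend to forecasters that see $x_t$ before predicting?

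## References

Abernethy, J., Bartlett, P. L., Rakhlin, A. and Tewari, A. (2008) Optimal strategies and minimax lower bounds for online convex games. *Conference on Learning Theory*.

Blanchard, M. (2024) Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems. *Symposium on Foundations of Computer Science*.

Blanchard, M., Zhang, J. and Jaillet, P. (2023) Quadratic memory is necessary for optimal query complexity in convex optimization: center-of-mass is Pareto-optimal. *Conference on Learning Theory*.

Chen, X. and Peng, B. (2023) Memory-query tradeoffs for randomized convex optimization. *Symposium on Foundations of Computer Science*.

Cutkosky, A. (2020) Better full-matrix regret via parameter-free online learning. *Advances in Neural Information Processing Systems*.

Cutkosky, A. and Sarlós, T. (2019) Matrix-free preconditioning in online learning. *International Conference on Machine Learning*.

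Davidson, K. R. and Szarek, S. J. (2001) Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, vol. 1, 317–366.

Duchi, J., Hazan, E. and Singer, Y. (2011) Adaptive subgradient methods for online learning and stochastic optimization. *Journal of Machine Learning Research*, **12**, 2121–2159.

Feinberg, V., Chen, X., Sun, Y. J., Anil, R. and Hazan, E. (2023) Sketchy: memory-efficient adaptive regularization with frequent directions. *Advances in Neural Information Processing Systems*.

Ghashami, M., Liberty, E., Phillips, J. M. and Woodruff, D. P. (2016) Frequent directions: simple and deterministic matrix sketching. *SIAM Journal on Computing*, **45**, 1762–1792.

Gupta, V., Koren, T. and Singer, Y. (2018) Shampoo: preconditioned stochastic tensor optimization. *International Conference on Machine Learning*.

Hazan, E., Agarwal, A. and Kale, S. (2007) Logarithmic regret algorithms for online convex optimization. *Machine Learning*, **69**, 169–192.

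Luo, H., Agarwal, A., Cesa-Bianchi, N. and Langford, J. (2016) Efficient second order online learning by sketching. *Advances in Neural Information Processing Systems*.

Luo, L., Chen, C., Zhang, Z., Li, W.-J. and Zhang, T. (2019) Robust frequent directions with application in online learning. *Journal of Machine Learning Research*, **20**.

Marsden, A., Sharan, V., Sidford, A. and Valiant, G. (2022) Efficient convex optimization requires superlinear memory. *Conference on Learning Theory*.

McMahan, H. B. (2017) A survey of algorithms and analysis for adaptive online learning. *Journal of Machine Learning Research*, **18**.

McMahan, H. B. and Streeter, M. (2010) Adaptive bound optimization for online convex optimization. *Conference on Learning Theory*.

Woodworth, B. and Srebro, N. (2019) Open problem: the oracle complexity of convex optimization with limited memory. *Conference on Learning Theory*.

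Zinkevich, M. (2003) Online convex programming and generalized infinitesimal gradient ascent. *International Conference on Machine Learning*.

## Appendix A. Proofs

The results are proved in the order stated, with each lemma placed before its first use.

**Proof of Theorem 1.** We first work in exact arithmetic. Start from $C_0=0$ and $\rho_0=1$, and set
$$\delta_t=\lambda_{2k}(C_{t-1}+g_tg_t^\top),\qquad C_t=(C_{t-1}+g_tg_t^\top-\delta_tI)_+,\qquad\rho_t=\rho_{t-1}+\delta_t,$$
where $(\cdot)_+$ replaces negative eigenvalues by zero. Then $C_t$ has rank less than $2k$, and $H_t=\rho_tI+C_t$ is nondecreasing. The learner is the regularized leader for these matrices.

Each matrix $C_{t-1}+g_tg_t^\top-C_t$ lies between $0$ and $\delta_tI$ and has trace $2k\delta_t$. Hence $D=G-C_T$ satisfies $0\preceq D\preceq G$, $D\preceq(\rho_T-1)I$ and $\operatorname{tr}D=2k(\rho_T-1)$. Computing the trace in an eigenbasis of $G$ gives
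$$2k(\rho_T-1)\le k(\rho_T-1)+\sum_{j>k}\lambda_j(G).$$
Therefore $u^\top H_Tu\le1+u^\top Gu+k^{-1}\sum_{j>k}\lambda_j(G)$.

Let $\Psi_t$ be the sum of the logarithms of the $2k$ largest eigenvalues of $H_t$. These are also the $2k$ largest eigenvalues of $H_{t-1}+g_tg_t^\top$, whose other eigenvalues equal $\rho_{t-1}$. The matrix determinant lemma gives
$$\log(1+g_t^\top H_{t-1}^{-1}g_t)=\Psi_t-\Psi_{t-1}.$$
Since $x\le2\log(1+x)$ on $[0,1]$, the sum in (1) is at most $2\Psi_T\le4k\log(1+T)$. This proves the regret bound.

For finite precision, put $\varepsilon=1/(dT)$ and store $\rho_t$, the gradient sum, and a $d\times(2k-1)$ factor of $C_t$. After each update, round the last two so that the sum and $C_t$ move by at most $\varepsilon$ in norm. Raise $\rho_t$ by between $\varepsilon$ and $2\varepsilon$, to a multiple of $\varepsilon$. This takes $O(kd\log(dT))$ bits.

Rounding can only increase $H_t$, and by at most $3\varepsilon I$, so monotonicity and the telescoping upper bound persist. The relations for $D$ acquire errors $O(dT\varepsilon)=O(1)$. Inequality (1) now applies to gradients perturbed by at most $\varepsilon$, which changes the linearized regret by at most $2T\varepsilon$. All these errors are absorbed by $C$. ∎

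Below, $\mathcal I$ denotes mutual information in nats.

**Lemma 1.** *If $x$ is uniform on the unit sphere of a $D$-dimensional Euclidean space, then for any random element $Y$,*
$$\mathbb E\|\mathbb E(x\mid Y)\|^2\le2\,\mathcal I(x;Y)/D.$$

*Proof.* Comparing even moments with those of a Gaussian gives $\mathbb Ee^{\langle\theta,x\rangle}\le e^{\|\theta\|^2/(2D)}$. By the Gibbs variational inequality, a law with mean $y$ has relative entropy at least $\langle\theta,y\rangle-\|\theta\|^2/(2D)$ from the uniform law. Take $\theta=Dy$, apply this to the conditional law of $x$, and average. ∎

**Proof of Theorem 2.** We may assume $L:=\mu_k\ge1$.

*Construction.* Let $r_i=2^{i-1}k$ for $1\le i\le J$, where $J$ is the largest index with $r_J\le d/256$. Put $N_i=\mu_{r_i}-\mu_{r_{i+1}}$ for $i<J$ and $N_J=\mu_{r_J}$, so that $\sum_iN_i=L$. Since $2r_J-k\ge r_J>d/512$,
$$W:=\sum_iN_ir_i\ge\frac12\sum_ir_i\mu_{r_i}\ge\frac12\sum_{j=k}^{2r_J-1}\mu_j\ge2^{-10}\sum_{j>k}\mu_j.\tag{6}$$
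Also $W\le\sum_j\mu_j$. Draw uniformly random nested subspaces $U_1\subset\dots\subset U_J$ with $\dim U_i=r_i$. For $i=1,\dots,J$ in turn, run $N_i$ phases with $U=U_i$ and $r=r_i$. Let $P$ be the projection onto the current $U$, and let $Q=I-P$.

At the start of a phase, let $S$ be the image under $Q$ of the sum of all earlier gradients. Let $\tilde S$ be a nearest point to $S$ in a fixed $2^{-14}$-net of the ball of radius $T$, of cardinality at most $(2^{16}T)^d$. Let $Z$ consist of $\tilde S$ and the learner's current state. By the hypothesis on $k$, the entropy of $Z$ is at most $rd/32$.

Draw a fresh uniform orthonormal basis $b_1,\dots,b_r$ of $U$ and an independent $z\sim\mathcal N(0,(8r/d)I)$. Put
$$n_j=r-j+1,\qquad B_j=b_j+\dots+b_r,\qquad h_j=B_j+z.$$
The phase consists of blocks $j=1,\dots,r/2$, each of $L$ rounds. Every round has an independent Bernoulli variable $\beta_t$ with mean $1/L$. Let $a_t=1$ if all earlier $\beta$'s in the block are zero, and $a_t=0$ otherwise. In round $t$ of block $j$ the loss is $\langle g_t,\cdot\rangle$, where
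$$g_t=\frac{a_t}2\Big(\beta_tb_j-\frac{m_t}L\Big),\qquad m_t=\mathbb E(b_j\mid\tilde S,h_j,w_t,a_t).$$
This is well defined recursively in $t$, and $\|g_t\|\le1$. The phases take $LW/2\le T$ rounds, and any remaining losses are zero. By the definition of $m_t$,
$$\mathbb E\langle g_t,w_t\rangle=0.\tag{7}$$

*The spectrum.* Let $\mathcal G_j$ be generated by $\omega$, $Z$, $b_{<j}$, $h_j$ and all the $\beta$'s of the phase. On $\{a_t=1\}$ the vector $b_j$ has not yet been played, so the phase can be simulated up to $w_t$ from these variables. Given $\mathcal G_j$, the vectors $b_j,\dots,b_r$ are exchangeable. Hence, on $\{a_t=1\}$,
$$n_jm_t=\mathbb E(B_j\mid\tilde S,h_j,w_t,a_t),\qquad\|m_t\|^2\le1/n_j\le2/r.\tag{8}$$
Each $b_j$ is played at most once, and $g_tg_t^\top\preceq\frac{a_t}2(\beta_tb_jb_j^\top+m_tm_t^\top/L^2)$. Summing over the $L$ phases gives
$$G\preceq\sum_iN_iP_{U_i}+E,\qquad E\succeq0,\quad\operatorname{tr}E\le1/2.$$
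The $j$th eigenvalue of the first term is at most $\mu_j$. Adding $E$ raises the eigenvalues by nonnegative amounts with total $\operatorname{tr}E$. Thus (4) holds for every $u\in\mathbb B$ orthogonal to $U_J$.

*The learner cannot predict $B_j$.* Let $I_j=\mathcal I(b_j;Z\mid b_{<j},\omega)$. The chain rule gives $\sum_jI_j\le rd/32$.

Put $x_j=B_j/\sqrt{n_j}$. Given $(U,Z,\omega,b_{<j})$, both $x_j$ and $b_j$ are uniform on the unit sphere of $U\cap\operatorname{span}(b_{<j})^\perp$. Hence $\mathcal I(x_j;Z\mid b_{<j},\omega)=I_j$. The capacity bound for the Gaussian channel gives
$$\mathcal I(x_j;h_j\mid Z,b_{<j},\omega)\le\frac{n_j}{2(8r/d)}\le\frac d{16}.$$
Given only $(b_{<j},\omega)$, the vector $x_j$ is uniform on the unit sphere of a space of dimension $d-j+1\ge d/2$. We apply Lemma 1 conditionally. Since the $\beta$'s of the phase are independent of all these variables,
$$\mathbb E\|\mathbb E(x_j\mid\mathcal G_j)\|^2\le4I_j/d+1/4.\tag{9}$$

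*The drift in one phase.* By (8) and $z=h_j-B_j$,
$$\mathbb E\{a_t\langle n_jm_t,z\rangle\}=\mathbb E\{a_t\langle B_j,h_j\rangle\}-\mathbb E\{a_t\|n_jm_t\|^2\}.$$
The first term on the right equals $n_j\mathbb Ea_t$. By conditional Jensen and (9), the second is at most $n_j(4I_j/d+1/4)\mathbb Ea_t$. Moreover $\mathbb E\|Pz\|^2=8r^2/d$, so (8) gives
$$\mathbb E\{a_t\langle m_t,Pz\rangle\}\le4\sqrt{r/d}\;\mathbb Ea_t\le\mathbb Ea_t/4.$$
Together these yield
$$\mathbb E\{a_t\langle m_t,Qz\rangle\}\ge(1/2-4I_j/d)\,\mathbb Ea_t.$$
Over the phase, $S$ changes by $\Delta=-(2L)^{-1}\sum_ta_tQm_t$. In every block, $L^{-1}\sum_t\mathbb Ea_t=1-(1-1/L)^L\ge1/2$. Therefore
$$-\mathbb E\langle\Delta,z\rangle\ge\frac14\Big(\frac r4-\frac r8\Big)=\frac r{32}.$$
Since $\mathbb E\|z\|^2=8r$, the Cauchy–Schwarz inequality gives $\mathbb E\|\Delta\|^2\ge2^{-13}r$. By (8) we also have $\|\Delta\|^2\le r/8$.

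*Accumulating the drift.* As in Abernethy et al. (2008), the increments add up because they are nearly orthogonal to the current sum. Since $\langle b_j,S\rangle=0$,
$$\langle m_t,S\rangle=\langle m_t,S-\tilde S\rangle+\mathbb E(\langle b_j,\tilde S-S\rangle\mid\tilde S,h_j,w_t,a_t).$$
Thus $|\langle m_t,S\rangle|\le2^{-13}$ and $2|\langle\Delta,S\rangle|\le2^{-14}r$. A phase therefore increases $\|S\|^2$ by at most $r$, and by at least $2^{-14}r$ in expectation.

Given $U_i$, the subspace $U_{i+1}$ is independent of the play so far. Passing to it multiplies $\mathbb E\|S\|^2$ by $(d-r_{i+1})/(d-r_i)$ and does not increase $\|S\|$. The product of these factors is at least $1/2$. The final value of $S$ thus satisfies $\|S\|^2\le W$ and $\mathbb E\|S\|^2\ge2^{-15}W$, whence $\mathbb E\|S\|\ge2^{-15}\sqrt W$.

Take $u=-S/\|S\|$, or $u=0$ if $S=0$. Then $u\perp U_J$, and (7) gives $\mathbb ER_T(u)=\mathbb E\|S\|$. The result follows from (6). ∎

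**Lemma 2.** *Let $\Gamma$ be an $m\times d$ standard Gaussian matrix and let $\tau>0$.*

(a) *If each of the fixed vectors $v_1,\dots,v_k$ is at distance more than $\tau$ from the span of its predecessors, then*
$$\mathbb P(\|\Gamma v_i\|\le0.3\tau\sqrt m\text{ for all }i)\le2^{-mk}.$$

(b) *Let $Y$ be independent of $\Gamma$, let $Z$ be any random element of $\{0,1\}^M$, and let $\zeta_0,\dots,\zeta_K$ be iid and independent of $(\Gamma,Y,Z)$. For a measurable map $F$ into $\mathbb R^d$, put $v_i=F(Z,Y,\zeta_i)$ and $V=\operatorname{span}(v_1,\dots,v_K)$. Then*
$$\mathbb P\{\|\Gamma v_0\|\le0.3\tau\sqrt m,\ \operatorname{dist}(v_0,V)>\tau\}\le\frac{M/m+2}{K+1}+\frac1m.$$

*Proof.* (a) Given $\Gamma v_1,\dots,\Gamma v_{i-1}$, the vector $\Gamma v_i$ is Gaussian with density at most $(2\pi\tau^2)^{-m/2}$. A ball of radius $s\sqrt m$ in $\mathbb R^m$ has volume at most $(2\pi es^2)^{m/2}$. Each conditional probability is therefore at most $(0.3\sqrt e)^m\le2^{-m}$.

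(b) Call $i\in\{0,\dots,K\}$ exceptional if $\|\Gamma v_i\|\le0.3\tau\sqrt m$ and $v_i$ is at distance more than $\tau$ from the span of the other $K$ vectors. Let $N$ be the number of exceptional indices. By exchangeability, the probability in question equals $\mathbb EN/(K+1)$.

For each fixed string $s$, the vectors $F(s,Y,\zeta_i)$ are independent of $\Gamma$. Applying (a) and a union bound over strings and index sets gives $\mathbb P(N\ge k)\le2^{M+K+1-mk}$. Summing the minimum of this bound and one over $k\ge1$ gives $\mathbb EN\le(M+K+1)/m+2$. ∎

We also use the following bounds from Davidson and Szarek (2001). For an $a\times b$ standard Gaussian matrix with $a\ge b$, the largest singular value exceeds $\sqrt a+\sqrt b+x$ with probability at most $e^{-x^2/2}$. The same bound holds for the probability that the smallest is below $\sqrt a-\sqrt b-x$.

**Proof of Theorem 3.**

*Construction.* Set
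$$q=\Big\lfloor\frac d{32pn}\Big\rfloor,\quad m=nq,\quad r=2m,\quad\Lambda=3000\sqrt{pn},\quad\sigma=\Lambda^{-p},\quad\tau_l=\frac{\Lambda^{l-p}}4.$$
The hypotheses give $q\ge4$, $d/q\le64pn$ and $pr\le d/16$. Draw independent $r\times d$ standard Gaussian matrices $A_1,\dots,A_p$.

For $0\le l\le p$, divide the rounds into consecutive *$l$-epochs* of length $n^l$. For $1\le l\le p$, the probe $\Xi_{l,t}$ is a $q\times r$ standard Gaussian matrix, drawn afresh at the start of each $(l-1)$-epoch and constant within it. With $e_1$ the first coordinate vector, define
$$D_{l,t}=\frac{\Xi_{l,t}A_l}{\|\Xi_{l,t}A_l\|},\qquad f_t(w)=\max\Big\{\sigma\big(\tfrac12-\langle e_1,w\rangle\big),\ \max_{1\le l\le p}\Lambda^{1-l}\|D_{l,t}w\|\Big\}.$$
These losses are convex and 1-Lipschitz, with values in $[0,1]$ on $\mathbb B$.

*The comparator.* Let $u$ be the normalized projection of $e_1$ onto $\bigcap_l\ker A_l$. Every subgradient of $f_t$ is a convex combination of $-\sigma e_1$ and vectors orthogonal to $u$, so $u^\top Gu\le T\sigma^2\le1$.

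By rotation invariance, $\mathbb E(1-\langle e_1,u\rangle^2)=pr/d\le1/16$. Markov's inequality gives $\mathbb P(\langle e_1,u\rangle<1/2)\le1/12$. We have $f_t(u)=0$ off this event and $f_t(u)\le\sigma/2$ on it. Hence
$$\mathbb Ef_t(u)\le\sigma/24.\tag{10}$$

*Plan for the learner.* Fix $t$. We construct random subspaces $V_0,\dots,V_p$ of dimension at most $q/4$, with $V_0=\operatorname{span}(w_t)$ and $V_p=\{0\}$, such that $\Xi_{l,t}$ is independent of $(A_l,V_{l-1})$. This independence holds for $l=1$ because $\Xi_{1,t}$ is fresh in round $t$. We show that, for each $l$,
$$\operatorname{dist}(w_t,V_{l-1})\le\tau_{l-1}\ \text{ and }\ \|D_{l,t}w_t\|\le\tau_{l-1}\quad\Longrightarrow\quad\operatorname{dist}(w_t,V_l)\le\tau_l,\tag{11}$$
except with probability $45/q+4M/(mq)$.

*From the probe to the whole matrix.* Write $\Xi=\Xi_{l,t}$. The subspace $A_lV_{l-1}$ has dimension at most $q/4$ and is independent of $\Xi$. So, except with probability $3e^{-q/32}\le36/q$,
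$$\|A_l\|\le3\sqrt d,\qquad\|\Xi\|\le3\sqrt r,\qquad\|\Xi y\|\ge\tfrac14\sqrt q\,\|y\|\quad\text{for all }y\in A_lV_{l-1}.$$
Suppose these bounds and the left side of (11) hold. Let $w'$ be the projection of $w_t$ onto $V_{l-1}$. Then $\|D_{l,t}w'\|\le2\tau_{l-1}$, so $\|\Xi A_lw'\|\le18\sqrt{rd}\,\tau_{l-1}$ and $\|A_lw'\|\le72\sqrt{rd/q}\,\tau_{l-1}$. Consequently
$$\|A_lw_t\|\le75\sqrt{rd/q}\,\tau_{l-1}\le900\sqrt{mpn}\,\tau_{l-1}=0.3\tau_l\sqrt m.\tag{12}$$

*From the whole matrix to a small subspace.* The $l$-epoch containing $t$ uses $n$ probes of level $l$, with $m$ rows in total. Let $\Pi$ be an $m\times r$ matrix, determined by these probes, whose rows are orthonormal and orthogonal to theirs. Put $\Gamma=\Pi A_l$, so that $\|\Gamma w_t\|\le\|A_lw_t\|$.

Suppose first that $l<p$. Let $Z$ be the learner's state at the start of this epoch, and let $\zeta_0=\Xi_{l+1,t}$. Let $Y$ consist of:

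- the seed and the matrices $A_{l'}$ with $l'\ne l$;
- all probes, at all levels and in all epochs, other than $\zeta_0$;
- the $n$ products of $A_l$ with the level-$l$ probes of this epoch.

Given the probes, $\Gamma$ and these products come from orthogonal row combinations of $A_l$. Hence $\Gamma$ is standard Gaussian and independent of $Y$. The probe $\zeta_0$ is not used before this epoch, so it is independent of $(\Gamma,Y,Z)$. The losses in the epoch are determined by $(Y,\zeta_0)$, so $w_t=F(Z,Y,\zeta_0)$ for some map $F$.

Apply Lemma 2(b) with $K=\lfloor q/4\rfloor$, $\tau=\tau_l$ and new independent copies $\zeta_1,\dots,\zeta_K$. Let $V_l$ be the resulting subspace. The probability that (12) holds while $\operatorname{dist}(w_t,V_l)>\tau_l$ is at most $4M/(mq)+9/q$. The pair $(A_{l+1},V_l)$ is a function of $(Z,Y,\zeta_1,\dots,\zeta_K)$, and so is independent of $\Xi_{l+1,t}$, as the next level requires.

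If $l=p$, the epoch starts in round one and the state is fixed. Then $w_t$ is independent of $\Gamma$. By Lemma 2(a), the probability that (12) holds while $\|w_t\|>\tau_p$ is at most $2^{-m}\le1/q$. This proves (11) at every level.

*Conclusion.* Since $M\ge d$, the total failure probability is at most
$$p\Big(\frac{45}q+\frac{4M}{nq^2}\Big)\le\frac{2880p^2n}d+\frac{16384p^3nM}{d^2}\le\frac12.$$
Suppose no failure occurs and $f_t(w_t)<\sigma/4$. Then $\|D_{l,t}w_t\|\le\tau_{l-1}$ for every $l$, and iterating (11) gives $\|w_t\|\le\tau_p=1/4$. The first term in $f_t(w_t)$ is then at least $\sigma/4$, a contradiction. Therefore
$$\mathbb Ef_t(w_t)\ge\sigma/8.\tag{13}$$
By (10) and (13), $\mathbb ER_T(u)\ge\sigma T/12$, which is the stated bound. ∎

**Proof of Corollary 1.** Take $n=\lceil(\log T)^{1/\epsilon}\rceil$ and $p=\lfloor\log T/\log n\rfloor$. For large $T$ we have $1\le p\le\log T$, and so
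$$40000p^3n\le(\log T)^{4+1/\epsilon},\qquad3000\sqrt p\le n^{0.6\epsilon}.$$
Apply Theorem 3 to the first $n^p\ge T/n$ rounds and use zero losses afterwards. The expected regret is at least
$$\tfrac1{12}(T/n)^{1/2-0.6\epsilon}.\tag{14}$$
The ratio of (14) to $T^{1/2-\epsilon}$ tends to infinity. ∎

**Proof of Corollary 2.** Let $f_t$ and $u$ be as in Corollary 1. In each case below, the new loss $\ell_t$ can be computed from $f_t$ and $w_t$. A learner for the $\ell_t$ is therefore a learner for the $f_t$ with the same memory.

(a) Take $\ell_t=(1+f_t)^2/4$, which is 1-Lipschitz on $\mathbb B$. The function $y\mapsto e^{-(1+y)^2/8}$ is concave and decreasing on $[0,1]$, so $\ell_t$ is $\frac12$-exp-concave. We have
$$\ell_t(w_t)-\ell_t(u)\ge\tfrac12f_t(w_t)-\tfrac34f_t(u).$$
By (10) and (13), the right side has mean at least $\sigma/32$ in each of the first $n^p$ rounds. The expected regret is thus at least $3/8$ of (14).

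(b) Take $x_t=g_t$. Convexity gives $\sum_t\langle x_t,w_t-u\rangle\ge R_T(u)$, and $\sum_t\langle x_t,u\rangle^2\le1$. Expanding the squares shows that the regret in squared loss is at least $2R_T(u)-1$. Since
$$0\le\log(1+e^y)-\log2-y/2\le y^2/8,$$
the regret in logistic loss is at least $R_T(u)/2-1/8$.

In every case, (14) gives the claim for large $T$. ∎
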